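\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\fa}{\mathfrak a}\newcommand{\cI}{\mathcal I}\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}\newcommand{\EG}{\boldsymbol\Gamma}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Irregular diagonal orbits through Diophantine lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

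\begin{abstract}
For every $d\ge3$ we give explicit lattices in $\R^d$ which lie on no proper subvariety defined over $\Qbar$, escape to the cusp at only a logarithmic rate under the diagonal group, and yet have an orbit that is neither dense nor homogeneous. Thus algebraic genericity and a logarithmic Diophantine condition, even together, do not force a diagonal orbit to be regular. The lattices are built from hypergeometric series, and we determine their orbit closures completely. The simplest case of the computation concerns $e^{C}\Z^d$, with $C$ the cyclic permutation matrix, and is a higher rank form of Euler's continued fraction.
\end{abstract}
\maketitle

\section{Introduction and results}

Let $G$ be a Lie group, $\Gamma<G$ a lattice and $H<G$ a closed subgroup. One would like to read off the closure of an orbit $Hx\subset G/\Gamma$ from the arithmetic of the point $x$. We use the following terms.

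\begin{definition}
The orbit $Hx$ is \emph{regular} if $\overline{Hx}=Lx$ for a closed subgroup $H<L<G$, and \emph{irregular} otherwise. It is \emph{divergent} if the map $h\mapsto hx$ is proper.
\end{definition}

When $H$ is generated by unipotent one parameter subgroups, Ratner \cite{R} proved that all orbits are regular. This paper is about the diagonal group. Throughout, $d\ge3$, $G=\SL_d(\R)$, and $X_d=G/\SL_d(\Z)$ is the space of unimodular lattices in $\R^d$. We put
\[
\fa=\Big\{t\in\R^d:\sum t_j=0\Big\},\qquad a_t=\diag(e^{t_1},\dots,e^{t_d}),\qquad A=\{a_t:t\in\fa\}.
\]
Let $D$ be the group of diagonal matrices of determinant $\pm1$. It acts on $X_d$ and contains $A$ with finite index. For $w\in\R^d$ we write $\|w\|$ for the supremum norm and $N(w)=w_1\cdots w_d$.

\subsection{Where the irregular $A$-orbits are}
Margulis \cite{M} conjectured that, for higher rank diagonal actions, irregular orbits come only from rank one factors. Maucourant \cite{Mau} disproved this for certain subgroups of $A$. For $A$ itself, counterexamples were found by Shapira \cite{S1}, Lindenstrauss and Shapira \cite{LS}, and Tomanov \cite{T}; see also the recent work of Wang and Wei \cite{WW}.

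In all the irregular $A$-orbits in $X_d$ that we know from the literature, the lattice has a nonzero vector on a coordinate hyperplane. Lindenstrauss and Shapira \cite[\S1.1]{LS} suggested that irregularity should always have such an explanation: the exceptional points should lie on countably many explicit proper subvarieties of $G$. A more cautious guess would also exclude points that are extremely close to these subvarieties. Such caution is suggested by Moshchevitin's counterexample \cite{Mos} to the inhomogeneous Littlewood problem, which is built from Liouville numbers. This leads to two conditions.

\begin{definition}
A lattice $x=g\Z^d\in X_d$ is \emph{algebraically generic} if $g$ lies on no proper subvariety of $\SL_d$ defined over $\Qbar$. It is \emph{logarithmically Diophantine}, with exponent $\kappa$, if for some $c>0$
\[
|N(w)|\ge c\,\big(\log(2+\|w\|)\big)^{-\kappa}\qquad\text{for all }0\ne w\in x.
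\]
\end{definition}

Almost every lattice has both properties, with any $\kappa>d-1$. The second is much stronger than the bound $|N(w)|\gg_\epsilon\|w\|^{-\epsilon}$ that the Subspace Theorem gives for nondegenerate algebraic lattices. Our main result is that the two together do not imply regularity.

\begin{theorem}\label{main}
For every $d\ge3$ there is an explicit dense set of lattices $x\in X_d$ with the following properties.
\begin{enumerate}
\item $x$ is algebraically generic.
\item $x$ is logarithmically Diophantine with exponent $d(d-1)/2$.
\item $\overline{Ax}\setminus Ax$ is a nonempty countable union of divergent $A$-orbits.
\item $x$ lies on no closed orbit of a proper closed subgroup of $G$ containing $A$.
\end{enumerate}
In particular $Ax$ is nowhere dense and irregular.
\end{theorem}

So the exceptional set proposed in \cite{LS} cannot consist of subvarieties defined over $\Qbar$, and a Diophantine hypothesis of the above strength does not repair the proposal. It also follows that density of $A$-orbits of algebraic lattices cannot be deduced from the growth estimate of the Subspace Theorem alone.

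\subsection{The lattices and their orbit closures}
Fix a positive integer $h$ and a vector $\alpha\in\Z^d$ whose entries are pairwise incongruent modulo $h$. Put $B=\alpha+h\Z^d$. For $b\in B$ let
\[
f_b(X)=\prod_{i=1}^d(X-b_i),\qquad \Delta(b)=\prod_{i<j}|b_i-b_j|,
\]
and for a polynomial $P$ and $1\le j\le d$ let
\begin{equation}\label{defS}
S_{b,j}(P)=\sum_{k\ge0}P(b_j+kh)\,w_j(b,k),\qquad w_j(b,k)=\prod_{l=1}^k\frac1{f_b(b_j+lh)}.
\end{equation}
Let $M_b$ be the matrix with entries $S_{b,j}(X^r)$, where $1\le j\le d$ and $0\le r<d$. We shall see that $|\det M_b|=\Delta(b)$. The lattices we study are
\[
x_{\alpha,h}=\Delta(\alpha)^{-1/d}M_\alpha\Z^d\in X_d .
\]
Their limits are elementary. For a partition $\cI$ of $\{1,\dots,d\}$ and $b\in B$ put
\[
V(\cI,b)=\bigoplus_{I\in\cI}\big\{(P(b_i))_{i\in I}:P\in\Z[X]\big\}\subset\Z^d,
\]
and let $y_{\cI,b}\in X_d$ be this lattice rescaled to covolume one. It has a nonzero vector on each coordinate axis, so its $A$-orbit is divergent.

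\begin{theorem}\label{closure}
For $x=x_{\alpha,h}$ we have
\[
\overline{Dx}=Dx\ \cup\bigcup_{|\cI|\ge2,\ b\in B}Dy_{\cI,b}.
\]
Every limit point of $a_tx$ as $t\to\infty$ in $\fa$ belongs to one of the orbits $Dy_{\cI,b}$.
\end{theorem}

Let $C$ be the matrix of the cyclic permutation $e_i\mapsto e_{i+1}$. For $h=nd$ and $\alpha=(0,n,\dots,(d-1)n)$, the orbit $Dx_{\alpha,h}$ contains $e^{C/n}\Z^d$; see \S\ref{expo}. Taking $d=3$ and $n=1$ gives the following.

\begin{corollary}
In $X_3$, the closure of $De^{C}\Z^3$ is the union of this orbit and the $D$-orbits of the rescaled lattices
\[
\{m\in\Z^3:\ m_i\equiv m_j \bmod k\},\qquad 1\le i<j\le3,\quad k\ge1,\quad 3\nmid k.
\]
\end{corollary}

For less symmetric parameters the lattice is algebraically generic.

\begin{theorem}\label{generic}
Suppose that the set $\{\alpha_1,\dots,\alpha_d\}\subset\Z/h\Z$ is preserved by no map $u\mapsto\pm u+c$ other than the identity. Then $x_{\alpha,h}$ is algebraically generic.
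\end{theorem}

\subsection{Products of linear forms}
The next theorem contains the Diophantine part of Theorem~\ref{main}.

\begin{theorem}\label{dioph}
For $x=x_{\alpha,h}$, the form $N$ does not vanish on $x\setminus\{0\}$, and
\[
0<\liminf_{w\in x,\ \|w\|\to\infty}|N(w)|\left(\frac{\log\|w\|}{\log\log\|w\|}\right)^{d(d-1)/2}<\infty .
\]
\end{theorem}

In \cite{S1,LS} a lattice $x$ is called GDP if $N(x+\omega)$ is dense in $\R$ for every $\omega\in\R^d$. This is the property behind the applications in \cite{LS} to inhomogeneous approximation. It too can fail for lattices that are algebraically generic and logarithmically Diophantine.

\begin{theorem}\label{grid}
Suppose that $h$ and all $\alpha_i$ are even, and let $x=x_{\alpha,h}$. Then there is $\omega\in\frac12x$ with $\inf_{w\in x+\omega}|N(w)|>0$.
\end{theorem}

The choice
\begin{equation}\label{choice}
\alpha=(0,2,4,\dots,2d-4,\,2d),\qquad h=4d+2
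\end{equation}
satisfies the hypotheses of both Theorem~\ref{generic} and Theorem~\ref{grid}. For $d=3$ it is $\alpha=(0,2,6)$, $h=14$.

\subsection{Earlier ideas, and what is left open}
The lattices $x_{\alpha,h}$ deform the orders $\Z[X]/(f_b-1)$. Cassels \cite{C} used such orders in his work on inhomogeneous forms, and Shapira \cite{S2} used them to produce compact $A$-orbits with full escape of mass. In those orbits $b$ is fixed. In ours it drifts as one moves along a single orbit.

The recurrences that cause the drift are the classical contiguity relations for ${}_0F_{d-1}$. Galochkin \cite{G1,G2} obtained sharp lower bounds, in terms of the height, for one linear form in the values of these series. To control all of $A$ at once we use a labelling argument in the manner of Sperner's lemma; topological arguments of this kind for $A$-orbits go back to McMullen \cite{McM}. Theorem~\ref{generic} is a direct application of theorems of Siegel--Shidlovskii and of Katz, along the lines of \cite{BBH}.

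Our orbits are unbounded. They do not decide the conjecture of Cassels and Swinnerton-Dyer \cite{CSD} and Margulis on bounded orbits, nor Littlewood's conjecture. The exponent $d(d-1)/2$ is larger than the threshold $d-1$ for a typical lattice, and our construction does not reach that threshold.

\section{Lattices coming from hypergeometric series}

From now on, implied constants depend only on $d$, $h$ and $\alpha$. We write $\one=(1,\dots,1)$ and $\diam b=\max_{i,j}|b_i-b_j|$. Note that $h\ge d\ge3$. For $b\in B$ and $i\neq j$, the integers $b_j-b_i+lh$ are all nonzero.

\subsection{The differential equation}\label{ode}
For $b\in B$ define the entire functions
\[
m_{jr}(z)=\sum_{k\ge0}(b_j+kh)^r\,w_j(b,k)\,z^k,
\]
so that $M_b=(m_{jr}(1))$. Put $\theta=hz\,\frac{d}{dz}$ and $y_j=z^{b_j/h}m_{j0}$. Then $\theta^ry_j=z^{b_j/h}m_{jr}$. We have $f_b(b_j)=0$, and $f_b(b_j+kh)w_j(b,k)=w_j(b,k-1)$ for $k\ge1$. Hence each $y_j$ solves
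\begin{equation}\label{kl}
f_b(\theta)\,y=z\,y .
\end{equation}
The Wronskian $\mathcal W=\det(\theta^ry_j)$ satisfies $\theta\mathcal W=(\sum b_i)\mathcal W$, so $\det(m_{jr}(z))$ is constant. Evaluating at $z=0$ gives
\begin{equation}\label{det}
\det (m_{jr}(z))=\det M_b=\prod_{i<j}(b_j-b_i).
\end{equation}

\subsection{The exponential case}\label{expo}
Let $h=nd$. In this subsection only, index the coordinates by $0\le j<d$, and let $\alpha_j=nj$. Then $w_j(\alpha,k)=j!/(n^{kd}(j+kd)!)$. For $P_r=X(X-n)\cdots(X-(r-1)n)$ we obtain
\[
S_{\alpha,j}(P_r)=n^jj!\sum_{\substack{l\ge0\\ l\equiv j-r\ (d)}}\frac1{n^l\,l!}=n^jj!\,\big(e^{C/n}\big)_{jr}.
\]
The polynomials $P_0,\dots,P_{d-1}$ form a $\Z$-basis of the integer polynomials of degree less than $d$. Therefore $e^{C/n}\Z^d\in Dx_{\alpha,h}$.

\subsection{Changing the parameter}
Let $\EG$ be Euler's Gamma function. For integers $u$ not divisible by $h$ put
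\[
\gamma(u)=\frac{h^{-u/h}}{\EG(1+u/h)} .
\]

\begin{lemma}\label{gam}
We have
\[
\gamma(u-h)=u\gamma(u),\qquad |\gamma(u)\gamma(-u)|=\frac{h\,|\sin(\pi u/h)|}{\pi|u|},
\]
and $\log|\gamma(u)|=-\frac uh\log|u|+O(|u|)$. Moreover $|\gamma(u')|\ll|\gamma(u)|$ whenever $u\le u'$.
\end{lemma}

\begin{proof}
The two identities are the functional equation and the reflection formula. For $u>0$ the second gives $|\gamma(-u)|\asymp h^{u/h}\EG(u/h)$. Stirling's formula now yields the estimate for both signs of $u$. As $u\to+\infty$, the function $\gamma(u)$ eventually decreases to $0$, while $h^{u/h}\EG(u/h)$ eventually increases to $\infty$. So $|\gamma|$ is within a bounded factor of a decreasing function.
\end{proof}

For $b\in B$ set
\[
W_j(b)=c_0\prod_{i\ne j}\gamma(b_j-b_i).
\]
The numbers $|\sin(\pi(b_i-b_j)/h)|$ do not depend on $b\in B$. By Lemma~\ref{gam} we may thus choose $c_0>0$ so that
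\begin{equation}\label{prodW}
\prod_j|W_j(b)|=\Delta(b)^{-1}\qquad(b\in B).
\end{equation}
Define linear maps $T_b:\Z[X]\to\R^d$ and vectors $v(b)$ by
\[
T_b(P)=\big(W_j(b)S_{b,j}(P)\big)_{j=1}^d,\qquad v(b)=T_b(1).
\]

\begin{lemma}\label{contig}
For $b\in B$, $1\le i\le d$ and $P\in\Z[X]$ the following hold.
\begin{enumerate}
\item $T_b\big((X-b_i)P\big)=T_{b+he_i}(P)$.
\item $T_{b+h\one}(P)=T_b\big(P(X+h)\big)$. In particular $v(b+h\one)=v(b)$.
\item The group $\Lambda=T_b(\Z[X])$ does not depend on $b$. It is a unimodular lattice in $Dx_{\alpha,h}$, and $T_b$ maps the polynomials of degree less than $d$ isomorphically onto it.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $b'=b+he_i$. For $j\ne i$ we have $W_j(b')=(b_j-b_i)W_j(b)$, and a telescoping product gives
\[
w_j(b',k)=\frac{b_j+kh-b_i}{b_j-b_i}\,w_j(b,k).
\]
This proves the identity in the $j$th coordinate. For the $i$th coordinate put $p=\prod_{l\ne i}(b_i+h-b_l)$. Then
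\[
W_i(b')=W_i(b)/p,\qquad w_i(b',k)=p\,(k+1)h\,w_i(b,k+1).
\]
The term $k=0$ of $S_{b,i}((X-b_i)P)$ vanishes, and the identity follows by shifting $k$.

(2) The numbers $W_j(b)$ and $w_j(b,k)$ depend only on differences of entries of $b$.

(3) Applying (1) for $i=1,\dots,d$ and then (2) gives $T_b(f_bP)=T_b(P(X+h))$. By division with remainder and induction on the degree, $T_b(\Z[X])$ is spanned by $T_b(1),\dots,T_b(X^{d-1})$. These are the columns of $\diag(W_j(b))M_b$, which has determinant $\pm1$ by \eqref{det} and \eqref{prodW}. By (1), $T_{b+he_i}(\Z[X])\subset T_b(\Z[X])$. Both lattices are unimodular, so they coincide. Taking $b=\alpha$ shows that $\Lambda\in Dx_{\alpha,h}$.
\end{proof}

Theorems \ref{closure}, \ref{dioph} and \ref{grid} are unaffected when $x$ is replaced by a point of $Dx$. We shall prove them for $\Lambda$.

\subsection{Chains}
A \emph{chain} consists of a point $b\in B$ and an ordering $(i_1,\dots,i_d)$ of the indices. Its \emph{vertices} are
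\[
b^{(r)}=b+h(e_{i_1}+\dots+e_{i_r}),\qquad 0\le r<d.
\]
By Lemma~\ref{contig},
\begin{equation}\label{newton}
v(b^{(r)})=T_b\Big(\prod_{s\le r}(X-b_{i_s})\Big).
\end{equation}
Hence $v(b^{(0)}),\dots,v(b^{(d-1)})$ is a basis of $\Lambda$. To \emph{rotate} a chain is to replace it by the point $b+he_{i_1}$ with the ordering $(i_2,\dots,i_d,i_1)$. Since $v(b+h\one)=v(b)$, rotation only permutes the basis cyclically.

The whole construction is compatible with permuting the coordinates of $\R^d$ and of $\alpha$. When studying one chain we may therefore assume that the ordering is $(1,\dots,d)$. In that case Lemma~\ref{gam} gives
\begin{equation}\label{ratio}
\frac{W_j(b^{(r)})}{W_j(b)}=
\begin{cases}
\prod_{s\le r}(b_j-b_s)&\text{if }r<j,\\[4pt]
\prod_{s>r}(b_j+h-b_s)^{-1}&\text{if }r\ge j.
\end{cases}
\end{equation}
We shall also use that $|u+h|\asymp|u|$ for integers $u$ not divisible by $h$.

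\begin{lemma}\label{size}
For $b\in B$ we have $v(b)_j=(1+\epsilon_j(b))W_j(b)$, where $|\epsilon_j(b)|\le\frac12$ and $\epsilon_j(b)\ll1/\diam b$. In particular $|N(v(b))|\asymp\Delta(b)^{-1}$.
\end{lemma}

\begin{proof}
Here $\epsilon_j(b)=\sum_{k\ge1}w_j(b,k)$. The denominator of $w_j(b,k)$ is $h^kk!$ times a product of nonzero integers, and for $k\ge1$ these include $b_j+h-b_i$ for every $i\ne j$. Thus
\[
|\epsilon_j(b)|\le\frac{e^{1/h}-1}{\max_{i\ne j}|b_j+h-b_i|}.
\]
Now $e^{1/3}-1<\frac12$ and $\max_i|b_j-b_i|\ge\frac12\diam b$. The last assertion follows from \eqref{prodW}.
\end{proof}

The next lemma says that there is no large cancellation in the determinant of a chain basis.

\begin{lemma}\label{terms}
For every chain and every map $\rho:\{1,\dots,d\}\to\{0,\dots,d-1\}$,
\[
\prod_{j=1}^d\big|W_j(b^{(\rho(j))})\big|\ll1 .
\]
\end{lemma}

\begin{proof}
Take the ordering $(1,\dots,d)$. By \eqref{ratio}, the quotient $|W_j(b^{(\rho(j))})/W_j(b)|$ is $\ll\prod_{s<j}|b_j-b_s|$ in both cases, since all the factors involved are nonzero integers. The product of these bounds over $j$ is $\Delta(b)$. Now apply \eqref{prodW}.
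\end{proof}

\section{Reduced bases along the orbit}

We now show that, wherever one is on the orbit, some chain gives an almost orthogonal basis. Put
\[
R(t)=\frac{\|t\|+3}{\log(\|t\|+3)}.
\]

\begin{proposition}\label{reduced}
For every $t\in\fa$ there is a chain with $\diam b\ll R(t)$ for which the basis $u_r=a_tv(b^{(r)})$ of $a_t\Lambda$ satisfies
\[
\prod_{r=0}^{d-1}\|u_r\|\ll1 .
\]
Consequently, for all real $c_0',\dots,c_{d-1}'$,
\begin{equation}\label{orth}
\Big\|\sum_rc'_ru_r\Big\|\gg\max_r|c'_r|\,\|u_r\| .
\end{equation}
\end{proposition}

Fix $t$. The \emph{label} of $b\in B$ is the least index $j$ at which $e^{t_j}|W_j(b)|$ is maximal. It does not change when $h\one$ is added to $b$. The plan is to find a chain whose vertices carry all $d$ labels and to apply Lemma~\ref{terms}. We first locate the labels.

\begin{lemma}\label{label}
If $b$ has label $j$, then $b_j-\min_ib_i\ll R(t)$.
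\end{lemma}

\begin{proof}
Let $b_l$ be the least entry of $b$. We may assume $j\ne l$; put $s=b_j-b_l\ge1$. By Lemma~\ref{gam},
\[
\left|\frac{W_j(b)}{W_l(b)}\right|=\left|\frac{\gamma(s)}{\gamma(-s)}\right|\prod_{i\ne j,l}\left|\frac{\gamma(b_j-b_i)}{\gamma(b_l-b_i)}\right|\le\exp\Big(-\frac{2s}h\log s+O(s)\Big).
\]
Since $j$ is the label, the left side is at least $e^{-2\|t\|}$. Hence $s\log s\ll\|t\|+1$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduced}]
Send $b=\alpha+hm\in B$ to the orthogonal projection of $m$ onto $\fa$. This identifies $B/h\Z\one$ with the vertex set of the triangulation of $\fa$ cut out by the hyperplanes $y_i-y_j\in\Z$. The maximal simplices of the triangulation are exactly the images of chains.

Let $\Psi:\fa\to\fa$ be the map that is affine on each simplex and takes the value $e_j-\one/d$ at each vertex with label $j$. Suppose that $y$ lies in a simplex having a vertex with label $j$. By Lemma~\ref{label},
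\[
\langle e_j-\one/d,\,y\rangle=y_j\le\min_iy_i+O(R(t)).
\]
On $\fa$ we have $\min_iy_i\le-\|y\|/(d-1)$. So $\langle\Psi(y),y\rangle<0$ on every large enough Euclidean sphere about the origin. By Brouwer's theorem, $\Psi$ vanishes somewhere.

At a zero of $\Psi$, the vector $\one/d$ is a convex combination of the $e_j$, with $j$ running over the labels of the vertices of one simplex. Thus we have a chain whose $d$ vertices carry the $d$ different labels. Let $b^{(\rho(j))}$ be the vertex with label $j$. By Lemma~\ref{size}, the relation $\sum t_j=0$, and Lemma~\ref{terms},
\[
\prod_r\|u_r\|\ll\prod_je^{t_j}\big|W_j(b^{(\rho(j))})\big|\ll1 .
\]
Lemma~\ref{label}, applied to $b^{(\rho(j))}$ for each $j$, gives $\diam b\ll R(t)$.

Finally let $w=\sum c'_ru_r$. The basis $(u_r)$ has determinant $\pm1$, so Cramer's rule gives $|c'_r|\ll\|w\|\prod_{s\ne r}\|u_s\|$. This implies \eqref{orth}.
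\end{proof}

\section{Proof of Theorem~\ref{closure}}

It remains to see how chain bases degenerate. Call a sequence $b_n\in B$ \emph{tidy} if each difference $b_{n,i}-b_{n,j}$ is either constant or tends to $\pm\infty$. Write $i\sim j$ in the first case. This is an equivalence relation, and every sequence in $B$ has a tidy subsequence.

\begin{lemma}\label{limit}
Let $(b_n)$ be tidy, with $1\not\sim d$. Let $\cI$ be the partition of $\{1,\dots,d\}$ into maximal intervals of consecutive equivalent indices. Let $U_n$ be the matrix with columns $v(b_n^{(0)}),\dots,v(b_n^{(d-1)})$, formed with the ordering $(1,\dots,d)$. Then there are invertible diagonal matrices $\delta_n$ such that $\delta_nU_n$ converges to a matrix whose columns are a basis of $V(\cI,b_1)$.
\end{lemma}

\begin{proof}
We drop the subscript $n$. Let $j$ belong to the part $I=\{p+1,\dots,q\}$ of $\cI$, and divide the $j$th row of $U$ by $W_j(b^{(p)})$. Since $\diam b\to\infty$, Lemma~\ref{size} shows that the entry in position $(j,r)$ becomes $(1+o(1))Q_{jr}$, where
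\[
Q_{jr}=W_j(b^{(r)})/W_j(b^{(p)}).
\]
We compute $Q_{jr}$ from \eqref{ratio}. All the factors below are nonzero integers.

If $p\le r<j$, then $Q_{jr}=\prod_{p<s\le r}(b_j-b_s)$, which is independent of $n$.

If $r<p$, then $Q_{jr}^{-1}=\prod_{r<s\le p}(b_j-b_s)$. This tends to infinity, because $p\not\sim j$.

If $r\ge j$, then
\[
Q_{jr}^{-1}=\prod_{s\le p}(b_j-b_s)\prod_{s>r}(b_j+h-b_s).
\]
For $p\ge1$ the factor with $s=p$ tends to infinity. For $p=0$ we have $j\sim1\not\sim d$, so the factor with $s=d$ tends to infinity.

The limit matrix is therefore block diagonal. The block with rows in $I$ has as columns the values at $(b_j)_{j\in I}$ of the polynomials
\[
\prod_{p<s\le r}(X-b_s),\qquad p\le r<q.
\]
These form a basis of $\Z[X]$ modulo $\prod_{s\in I}(X-b_s)$. The columns thus form a basis of $\{(P(b_j))_{j\in I}:P\in\Z[X]\}$, a lattice that depends only on the differences within $I$.
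\end{proof}

\begin{proof}[Concluding the proof of Theorem~\ref{closure}]
Suppose that $t_n\to\infty$ and $a_{t_n}\Lambda\to y\in X_d$. Choose chains as in Proposition~\ref{reduced}, with base points $b_n$, and let $U_n$ be the matrices of their bases. Passing to a subsequence, we may assume that the ordering is fixed and that $(b_n)$ is tidy.

The columns of $a_{t_n}U_n$ are bounded below in norm, since the lattices converge. The product of their norms is bounded, so each is bounded above. After passing to a further subsequence, $a_{t_n}U_n$ converges to a matrix $U'$ with $y=U'\Z^d$.

If all indices were equivalent, the $b_n$ would differ by multiples of $h\one$. Then $U_n$ would be constant and $a_{t_n}$ would converge, contrary to assumption. So two indices that are cyclically adjacent in the ordering are inequivalent. Rotate the chains until these are the last and the first, and permute the coordinates so that the ordering is $(1,\dots,d)$.

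Lemma~\ref{limit} now applies, with $|\cI|\ge2$. Both $a_{t_n}U_n$ and $\delta_nU_n$ have invertible limits. Hence $a_{t_n}\delta_n^{-1}$ converges to an invertible diagonal matrix, which carries $V(\cI,b_1)$ to $y$. So $y\in Dy_{\cI,b_1}$. As $A$ has finite index in $D$, this proves the last assertion of the theorem and one inclusion.

For the other inclusion, let $b\in B$ and $\cI=\{I_1,\dots,I_k\}$ with $k\ge2$. Permute the coordinates so that $I_1,\dots,I_k$ are consecutive intervals. Put $b_{n,i}=b_i+nhs$ for $i\in I_s$. Lemma~\ref{limit} gives $\delta_n\Lambda\to V(\cI,b)$. Rescaling $\delta_n$ to have determinant $\pm1$, we obtain $y_{\cI,b}\in\overline{D\Lambda}$.
\end{proof}

\begin{remark}
Every point of $\overline{Ax_{\alpha,h}}$ has trivial stabilizer in $A$. This is clear on the divergent orbits. A nontrivial stabilizer of $x_{\alpha,h}$ would make it a limit point, so it would lie in some $Dy_{\cI,b}$, which Theorem~\ref{dioph} forbids. The closure is a countable union of orbits, so it carries no $A$-invariant probability measure. The orbit therefore loses all its mass to the cusp, although by \eqref{short} below it enters the cusp only to logarithmic depth.
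\end{remark}

\section{Application to products of linear forms}

\begin{proof}[Proof of Theorem~\ref{dioph}]
Put $\kappa=d(d-1)/2$. For $t\in\fa$ take the basis of Proposition~\ref{reduced}. By Lemma~\ref{size},
\[
\|u_r\|^d\ge|N(v(b^{(r)}))|\gg\Delta(b^{(r)})^{-1}\gg R(t)^{-\kappa}.
\]
Together with \eqref{orth} this gives
\begin{equation}\label{short}
\|a_tw\|^d\gg R(t)^{-\kappa}\qquad(0\ne w\in\Lambda,\ t\in\fa).
\end{equation}

Let $w\in\Lambda$ have large norm $H$. Put $\eta_j=\max(|w_j|,H^{-d})$, so that $\prod\eta_j\le\max(|N(w)|,H^{-1})$. Choose $t\in\fa$ such that the numbers $e^{t_j}\eta_j$ are all equal. Then $\|t\|\ll\log H$ and $\|a_tw\|^d\le\prod\eta_j$. By \eqref{short},
\[
\max\big(|N(w)|,H^{-1}\big)\gg\Big(\frac{\log\log H}{\log H}\Big)^{\kappa}.
\]
For large $H$ the maximum must be $|N(w)|$, which proves the lower bound. Applying it to large multiples of a vector shows that $N$ has no zero on $\Lambda\setminus\{0\}$.

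For the upper bound take $b_i=\alpha_i+nhi$ with $n\to\infty$. Lemmas \ref{gam} and \ref{size} give $|N(v(b))|\asymp n^{-\kappa}$ and $\log\|v(b)\|\asymp n\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{grid}]
To a chain attach the class of $\frac12\sum_rv(b^{(r)})$ in $\frac12\Lambda/\Lambda$. All entries of $b$ are even. So by \eqref{newton} this is the class of $\frac12T_b(1+X+\dots+X^{d-1})$, and it does not depend on the ordering. It is also unchanged by rotation. Rotating a chain whose ordering starts with $i$, we see that $b$ and $b+he_i$ give the same class. Hence all chains give one and the same class $\omega+\Lambda$.

Let $w\in\omega+\Lambda$ and $t\in\fa$. In the basis of Proposition~\ref{reduced}, every coordinate of $a_tw$ lies in $\frac12+\Z$. By \eqref{orth},
\[
\|a_tw\|\gg\max_r\|u_r\|\gg1,
\]
where the last step uses that the basis has determinant $\pm1$. Since $|N(w)|=\inf_t\|a_tw\|^d$, the theorem follows.
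\end{proof}

\section{Proofs of Theorems~\ref{generic} and~\ref{main}}

We need two known results. The first is the theorem of Siegel and Shidlovskii \cite[Chapter 4]{Sh}.

\begin{theorem}\label{SS}
Let $F=(F_1,\dots,F_n)$ be a vector of $E$-functions with $F'=\mathcal AF$, where $\mathcal A$ is a matrix over $\Qbar(z)$. Let $\xi\ne0$ be an algebraic number which is not a pole of $\mathcal A$. Then the transcendence degree of $F_1(\xi),\dots,F_n(\xi)$ over $\Qbar$ equals that of $F_1,\dots,F_n$ over $\C(z)$.
\end{theorem}

The second is the case of type $(d,0)$ of \cite[Theorem 3.6]{K}; see also \cite{KP,BBH}. In this type the equation is always irreducible, the hypothesis below says that it is not Kummer induced, and the exceptional groups listed in \cite{K} do not arise.

\begin{theorem}\label{Katz}
Let $\lambda_1,\dots,\lambda_d\in\Q$ be distinct modulo $\Z$. Suppose that their set in $\Q/\Z$ is invariant under no nontrivial translation. Let $\cG<\mathrm{GL}_d(\C)$ be the differential Galois group over $\C(z)$ of
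\[
\prod_i\Big(z\frac d{dz}-\lambda_i\Big)y=czy,\qquad c\ne0.
\]
Then the derived group of $\cG^0$ is $\SL_d$, $\mathrm{SO}_d$ or $\mathrm{Sp}_d$ in its standard representation.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{generic}]
Use the notation of \S\ref{ode} with $b=\alpha$. Theorem~\ref{Katz} applies to \eqref{kl}, with $\lambda_i=\alpha_i/h$.

Suppose that the derived group of $\cG^0$ is $\mathrm{SO}_d$ or $\mathrm{Sp}_d$. Then $\cG$ normalizes it, and so preserves a nondegenerate bilinear form up to scalars. The spectrum of every element of $\cG$ is therefore invariant under some map $\zeta\mapsto\zeta_0/\zeta$. The monodromy around $z=0$ belongs to $\cG$ and has eigenvalues $e^{2\pi i\alpha_j/h}$. So $\{\alpha_j\}\subset\Z/h\Z$ is preserved by a map $u\mapsto c-u$, contrary to the hypothesis. Hence $\cG\supset\SL_d$.

It follows that the functions $\theta^ry_j$ have transcendence degree $\dim\cG\ge d^2-1$ over $\C(z)$. The factors $z^{\alpha_j/h}$ are algebraic, so the functions $m_{jr}(z^d)$ have the same transcendence degree. Now
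\[
m_{j0}(z^d)=\sum_{k\ge0}\frac{(z/h)^{dk}}{\prod_{i=1}^d\big(1+(\alpha_j-\alpha_i)/h\big)_k}
\]
is one of Siegel's hypergeometric $E$-functions; here $(\cdot)_k$ is the rising factorial. The relation $\theta m_{jr}=m_{j,r+1}-\alpha_jm_{jr}$ shows that all the $m_{jr}(z^d)$ are $E$-functions. Together with \eqref{kl}, it shows that those with $r<d$ satisfy a first order system over $\Q(z)$ whose only finite pole is $z=0$.

By Theorem~\ref{SS} with $\xi=1$, the entries of $M_\alpha$ have transcendence degree at least $d^2-1$ over $\Qbar$. Multiply $M_\alpha$ by the algebraic number $\Delta(\alpha)^{-1/d}$, and change the sign of a column if necessary. The result is an element of $\SL_d(\R)$ that represents $x_{\alpha,h}$. Since $\SL_d$ is irreducible of dimension $d^2-1$, this element lies on no proper subvariety defined over $\Qbar$.
\end{proof}

\begin{proof}[Concluding the proof of Theorem~\ref{main}]
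Take $\alpha$ and $h$ as in \eqref{choice}. The gaps between cyclically consecutive $\alpha_i$ in $\Z/h\Z$ are $2,\dots,2,4,2d+2$. The longest gap occurs once, and its two neighbours have different lengths. So the hypothesis of Theorem~\ref{generic} holds.

Write $x_0=x_{\alpha,h}=g\Z^d$ with $g\in G$. We show that each lattice $x=gq\Z^d$ with $q\in\SL_d(\Q)$ has properties (1)--(4). These lattices are dense in $X_d$. Given $q$, fix an integer $n\ge1$ with $nx_0\subset x\subset n^{-1}x_0$. Property (1) follows from Theorem~\ref{generic}, and property (2) from Theorem~\ref{dioph}.

By Mahler's criterion, a sequence $a_{t_k}x$ is bounded if and only if $a_{t_k}x_0$ is. By Theorem~\ref{closure}, $a_tx$ therefore has limit points as $t\to\infty$. Each limit point $y$ satisfies $ny_0\subset y\subset n^{-1}y_0$ for some $y_0$ in one of the orbits $Dy_{\cI,b}$. Such lattices $y$ fill only countably many $A$-orbits. Each has a nonzero vector on every axis, so its orbit is divergent, and by (2) it is not in $Ax$. This proves (3).

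For (4), suppose that $Lx$ is closed for a proper closed subgroup $L$ containing $A$. The orbit of the identity component is then closed too, so we may take $L$ connected. Its Lie algebra is the sum of the diagonal subalgebra and the root spaces indexed by a transitive set of pairs $(i,j)$, and this set does not contain all pairs. Hence $L$ preserves a nonzero proper coordinate subspace $U$ of $\R^d$. The orbit $Lx$ contains a limit point $y$ as above, and $y\cap U\ne\{0\}$. It follows that $x\cap U\ne\{0\}$, which contradicts (2).

Finally, $\overline{Ax}$ has measure zero by (3), so it is nowhere dense. In particular it is not $Gx$, and by (4) it is not $Lx$ for a proper closed subgroup $L$ containing $A$. Thus $Ax$ is irregular.
\end{proof}

\end{document}
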